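\documentclass[oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\SideTitle}[1]{\bigbreak\noindent$\bullet$\enskip\textsc{#1}\par\nobreak\smallskip}
\newcommand{\ZFCm}{\mathsf{ZFC}^-}
\newcommand{\KPI}{\mathsf{KP}_\infty}
\newcommand{\Vex}{\textup{``$V_\eta$ exists''}}
\newcommand{\Einf}{E_\infty}
\newcommand{\ET}{E_{\infty T}}
\newcommand{\WI}{\textup{Weak-Indiv}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
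\newcommand{\cT}{\mathcal T}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\restr}{\mathord{\upharpoonright}}
\DeclareMathOperator{\Th}{Th}

\begin{document}
\title[Partitions of universal equivalence relations]
{Partitions of universal equivalence relations\\ and Borel determinacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A countable Borel equivalence relation is \emph{indivisible} if, for every Borel set $B$, it is Borel reducible to its restriction to $B$ or to its restriction to the complement of $B$. Marks, Slaman and Steel used Borel determinacy to prove that the universal relation $\Einf$ is indivisible, and asked whether this use is necessary. Marks proved the same for the universal treeable relation $\ET$.

We show, in $\mathsf{ZFC}$ without the Power Set axiom:
\[
\text{Borel determinacy}\iff \Einf\text{ is indivisible}\iff \ET\text{ is indivisible}.
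\]
Hence neither partition theorem is provable in Zermelo set theory with Choice. The reversal needs only a much weaker property: that one colour out of continuum many can be omitted by a countable-to-one image of $\ET$.
\end{abstract}
\maketitle

\section*{Introduction}

Jackson, Kechris and Louveau \cite[6.5(C)]{JKL02} asked whether a universal countable Borel equivalence relation can be cut into two Borel pieces, neither of them universal. Marks, Slaman and Steel \cite[\S3]{MSS16} showed that it cannot: $\Einf$ is indivisible. Their proof rests on Martin's Borel determinacy theorem \cite{Mar75}, which by Friedman's work \cite{Fri71} needs uncountably many iterates of the power set. They asked whether the partition theorem needs these iterates too, and raised the stronger question whether it implies Borel determinacy over a simple base theory. We answer both questions affirmatively.

Marks \cite{Mks17} extended the partition theorem to other relations, among them $\ET$. He also showed that his game lemmas, which provide \emph{continuous equivariant} maps, are equivalent to Borel determinacy.\footnote{A footnote in \cite{Mks17} credits Hachtman with resolving the questions raised there about consequences of these lemmas. We know of no written account of that work, and cannot say whether it bears on indivisibility.} Indivisibility provides less. The reduction need not respect any group action, and its Borel rank may far exceed that of the partition. A reversal must therefore produce one Borel partition which defeats reductions of all ranks.

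\begin{theorem*}[\ref{thm:equiv}]
Over $\ZFCm$, Borel determinacy is equivalent to the indivisibility of $\Einf$, and to the indivisibility of $\ET$.
\end{theorem*}

\begin{corollary*}[\ref{cor:ZC}]
There is a transitive model of Zermelo set theory with Choice in which every countable Borel equivalence relation splits into two invariant Borel pieces, neither of which receives a countable-to-one Borel homomorphism from $\ET$.
\end{corollary*}

The proof has two parts. In \S\ref{sec:weak} we attach a countable set of reals to each class of a given relation, in such a way that any copy of a certain treeable relation has its parameter in this set. The closest earlier result is Steifer's \cite[Lemma 3.1]{Ste26}: if $f$ is a countable-to-one Turing invariant Borel map, then $b\le_T f(b\oplus y)$ for most $y$. For $\Einf$ alone, his lemma could replace \S\ref{sec:weak}. To reach $\ET$ we use, instead of his decoding procedure, a uniqueness argument in a compact group.

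In \S\ref{sec:models} we suppose that models with many power sets do not exist. We show that the parameter can then be singled out from the countable set, provided it is the theory of a suitable level of the constructible hierarchy. This uses Friedman's comparison of illfounded models, in the pseudo-wellfounded form due to Sami \cite{Sam22}. The equivalences are collected in \S\ref{sec:det}. No attempt is made to match Borel ranks with numbers of power sets.

\section{Preliminaries and notation}

Our references are Kechris \cite{Kec95} for classical descriptive set theory, Moschovakis \cite{Mos09} for the effective theory, and Barwise \cite{Bar75} for admissible sets. Baire space is $\cN$. Turing and hyperarithmetic reducibility are $\le_T$ and $\le_h$.

\subsection{The base theory}
We work in $\ZFCm$, that is, $\mathsf{ZFC}$ without Power Set, formulated with Collection and the wellordering principle. Polish spaces may be proper classes, and Borel sets, maps and measures are handled through their codes. The classical results quoted below have their usual proofs in this theory. So do the absoluteness theorems of Mostowski and Shoenfield, see \cite[Ch.~VII]{Sim09}. Determinacy is not used before \S\ref{sec:det}.

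The statement $\Vex$ says that the sets of rank $<\eta$ form a set. A transitive model of it is understood to contain $\eta$. We write $\KPI$ for Kripke--Platek set theory with Infinity and the full Foundation scheme.

\subsection{Equivalence relations}
Let $E,F$ be countable Borel equivalence relations on standard Borel spaces. A \emph{weak reduction} of $F$ to $E$ is a countable-to-one Borel map $f$ such that $x\,F\,y\Rightarrow f(x)\,E\,f(y)$. Every Borel reduction is one, and weak reductions compose. A function is \emph{$E$-invariant} if it is constant on each class. We call $E$, on $X$, \emph{indivisible} if for every Borel $B\subseteq X$,
\[
E\le_B E\restr B\quad\text{or}\quad E\le_B E\restr(X\setminus B).
\]
This depends only on the bireducibility class of $E$.

Let $F(\Gamma)$ be the orbit relation of the shift of a countable group $\Gamma$ on the free part of $(2^\omega)^\Gamma$. Free Borel actions of the free groups $\F_n$ have treeable orbit relations, and we may take $\ET=F(\F_2)$, see \cite[\S3]{JKL02}.

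\subsection{Countable sections}\label{ss:sections}
By the Lusin--Novikov theorem, a Borel set with countable sections is a countable union of Borel graphs. In particular, a Borel map $f$ is countable-to-one iff there is a Borel map $n$ into $\omega$ such that $x\mapsto(n(x),f(x))$ is injective. We also need Lusin's theorem that an analytic set with countable sections is included in a Borel set with countable sections. See \cite[\S18, \S35]{Kec95}.

\subsection{Constructibility}\label{ss:L}
Let $z\subseteq\omega$. The levels $L_\lambda[z]$, for $\lambda>\omega$, are regarded as structures for $\in$ and a constant naming $z$. If $\lambda$ is a limit, the sequence of earlier levels and the canonical wellordering are definable over $L_\lambda[z]$, uniformly in $\lambda$ and provably in $\KPI$. Hence the elements definable from a given set of parameters form an elementary substructure. Also, by induction on $\xi\le\lambda$, each element of $L_\xi[z]$ is definable over $L_\lambda[z]$ from ordinals below $\xi$.

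\section{Weak indivisibility}\label{sec:weak}

Here is the property that we shall actually reverse.

\begin{definition}
For a countable Borel equivalence relation $E$ on $X$, $\WI(E)$ is the statement:
\begin{quote}
\emph{For every $E$-invariant Borel map $h\colon X\to2^\omega$, there is a weak reduction $f$ of $\ET$ to $E$ such that $h\circ f$ is not onto $2^\omega$.}
\end{quote}
\end{definition}

If $E$ is indivisible and $\ET$ weakly reduces to $E$, then $\WI(E)$ holds: apply indivisibility to $B=\{x\mid h(x)(0)=0\}$.

The purpose of this section is to show that weak reductions of $\ET$ necessarily preserve some information.

\SideTitle{A treeable relation.}

Let $K=\SL_2(\Z_3)$, where $\Z_3$ is the ring of $3$-adic integers, and let $\mu$ be its Haar probability measure. Let $K_n$ be the kernel of reduction modulo $3^n$. The matrices
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
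$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$
freely generate a subgroup $\Lambda$ of $K$. The following facts are derived from classical theorems in the Appendix.

\begin{proposition}\label{prop:group}\leavevmode
\begin{enumerate}
\item There are $s_1,\dots,s_k\in\Lambda$, not necessarily distinct, such that the operator
\[
(P\psi)(y)=\frac1k\sum_{i=1}^k\psi(s_iy)
\]
satisfies $\|P\psi\|_2\le\frac1{40}\|\psi\|_2$ for all $\psi\in L^2(K,\mu)$ of mean zero.
\item There is a continuous injection $a\mapsto d_a$ of $2^\omega$ into $K$ such that, for every $a$, the two generators of $\Lambda$ together with $d_a$ freely generate a free group of rank $3$.
\end{enumerate}
\end{proposition}

Fix these objects. Let $\F_3=\Lambda*\langle t\rangle$ act on $2^\omega\times K$ by
\[
s\cdot(a,y)=(a,sy)\quad(s\in\Lambda),\qquad t\cdot(a,y)=(a,d_ay),
\]
and let $R$ be the orbit relation. The action is free, so $R\le_B\ET$.\footnote{Varying one generator over a fixed action of $\F_2$ is a device used by T\"ornquist \cite{Tor06}. For rigidity theorems about translation actions with spectral gap, see Ioana \cite{Ioa16}.}

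Call $C\subseteq K$ \emph{$\theta$-stable} if, for each $y\in C$, we have $s_iy\in C$ for at least $\theta k$ of the indices $i\in\{1,\dots,k\}$. Part (1) of the next lemma is a compact version of the majority estimates in \cite[Lemma 3.2]{Ste26} and \cite[Lemma 2.7]{Liu26}. In part (2), note that the set is not assumed to have positive measure.

\begin{lemma}\label{lem:stable}\leavevmode
\begin{enumerate}
\item Every compact $B\subseteq K$ with $\mu(B)\ge\frac{39}{40}$ has a compact $\frac9{10}$-stable subset $C$ with $\mu(C)\ge\frac{19}{20}$.
\item Every nonempty compact $\frac45$-stable set $A$ has $\mu(A)\ge\frac34$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Define an increasing sequence of open sets by
\[
O_0=K\setminus B,\qquad O_{n+1}=O_0\cup\{y\mid P1_{O_n}(y)>\tfrac1{10}\}.
\]
If $\mu(O_n)\le\frac1{20}$, Chebyshev's inequality gives
\[
\mu\{P1_{O_n}>\tfrac1{10}\}\le 20^2\,\|P(1_{O_n}-\mu(O_n))\|_2^2\le\tfrac14\mu(O_n)\le\tfrac1{80},
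\]
so $\mu(O_{n+1})\le\frac1{20}$ too. Hence $O=\bigcup_nO_n$ has measure at most $\frac1{20}$. If $P1_O(y)>\frac1{10}$, then $P1_{O_n}(y)>\frac1{10}$ for some $n$, and so $y\in O$. Thus $C=K\setminus O$ is as required.

(2) The set $A_n=AK_n$ is clopen and nonempty, so $m=\mu(A_n)>0$. It is $\frac45$-stable, because left and right translations commute. Therefore
\[
\tfrac45m\le\langle P1_{A_n},1_{A_n}\rangle\le m^2+\tfrac1{40}m,
\]
and $m\ge\frac34$. Since $A$ is closed, the sets $A_n$ decrease to $A$.
\end{proof}

\SideTitle{Recovering the parameter.}

\begin{theorem}\label{thm:recover}
Let $E$ be a countable Borel equivalence relation on $\cN$. There is a Borel set $D\subseteq\cN\times2^\omega$ such that:
\begin{enumerate}
\item each section $D_x$ is countable and nonempty, and depends only on the $E$-class of $x$;
\item for every weak reduction $f$ of $R$ to $E$, and every $a\in2^\omega$,
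\[
\mu\{y\in K\mid a\in D_{f(a,y)}\}>0.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
On $X=\omega\times\cN$, set $(n,x)\,E^*\,(n',x')\Leftrightarrow x\,E\,x'$. By the Feldman--Moore theorem, $E^*$ is induced by a Borel action of a countable group $G$. Give $X$ a zero-dimensional Polish topology, with the same Borel sets, in which $G$ acts by homeomorphisms (see \cite[\S13]{Kec95}). Fix a countable algebra $\mathcal A$ of clopen sets which is a base for it.

A \emph{rule} is a map $r\colon X\to X$ of the form $r(p)=\gamma(p)\cdot p$, where $\gamma\colon X\to G$ takes finitely many values, each on a set in $\mathcal A$. Rules are continuous, and there are countably many of them.\footnote{The integer coordinate and the rules play the part of the tags and tables of \cite[\S3.1]{Ste26}.}

Let $\vec r=(r_0,\dots,r_k)$ be a tuple of rules. An \emph{$\vec r$-chart for $a$} is a continuous injection $\varphi\colon C\to X$, where $C\subseteq K$ is nonempty, compact and $\frac9{10}$-stable, such that for all $y\in C$,
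\begin{align*}
d_ay\in C&\implies\varphi(d_ay)=r_0(\varphi(y)),\\
s_iy\in C&\implies\varphi(s_iy)=r_i(\varphi(y))\qquad(1\le i\le k).
\end{align*}

\textsc{Claim.} If the range of an $\vec r$-chart for $a$ meets the range of an $\vec r$-chart for $a'$, then $a=a'$.

Let the charts be $\varphi\colon C\to X$ and $\varphi'\colon C'\to X$, with $\varphi(y_0)=\varphi'(y_0')$. For any $v\in K$, the map $y\mapsto\varphi'(yv^{-1})$ on $C'v$ is again an $\vec r$-chart for $a'$. So we may assume $y_0=y_0'$. Then
\[
A=\{y\in C\cap C'\mid\varphi(y)=\varphi'(y)\}
\]
is compact and nonempty. For $y\in A$, at least $\frac45k$ indices $i$ have $s_iy\in C\cap C'$, and for these
\[
\varphi(s_iy)=r_i(\varphi(y))=r_i(\varphi'(y))=\varphi'(s_iy).
\]
So $A$ is $\frac45$-stable, and $\mu(A)\ge\frac34$ by Lemma \ref{lem:stable}(2). There is thus a point $y$ such that $y$, $d_ay$ and $d_{a'}y$ all lie in $A$. Now
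\[
\varphi(d_ay)=r_0(\varphi(y))=r_0(\varphi'(y))=\varphi'(d_{a'}y)=\varphi(d_{a'}y).
\]
As $\varphi$ is injective, $d_a=d_{a'}$. This proves the Claim.
\smallbreak

Let $S\subseteq X\times2^\omega$ consist of the pairs $(p,a)$ such that, for some $\vec r$, the point $p$ is in the range of an $\vec r$-chart for $a$. By the Claim, each section $S_p$ is countable.

To see that $S$ is analytic, identify a chart with its graph $\Phi$, a point of the Polish space of nonempty compact subsets of $K\times X$. Stability of the projection of $\Phi$ to $K$ is a closed condition. The other requirements are that $\Phi$ be the graph of an injection (continuity then follows from compactness) and obey the rules. For fixed $\vec r$, they say that $\{a\}\times\Phi\times\Phi$ avoids a certain $F_\sigma$ set, which is a $G_\delta$ condition on $(a,\Phi)$. So $S$ is a projection of a Borel set.

By \ref{ss:sections}, there is a Borel set $S^+\supseteq S$ with countable sections, and we may take these to be nonempty. Put
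\[
D_x=\bigcup_{g\in G}S^+_{g\cdot(0,x)}.
\]
Then $D$ is Borel and satisfies (1).

For (2), let $f$ and $a$ be given. By \ref{ss:sections}, there is a Borel injection $\psi\colon K\to X$ of the form $\psi(y)=(n(y),f(a,y))$. Write $s_0=d_a$. For $0\le i\le k$ we have $\psi(s_iy)\,E^*\,\psi(y)$. Since $\psi$ is a Borel isomorphism onto a Borel set, there are Borel maps $\gamma_i\colon X\to G$ with
\[
\psi(s_iy)=\gamma_i(\psi(y))\cdot\psi(y)\qquad(y\in K).
\]
The algebra $\mathcal A$ is dense in the measure algebra of $\psi_*\mu$. Approximating the $\gamma_i$, we obtain rules $r_0,\dots,r_k$ such that the Borel set
\[
\{y\mid\psi(s_iy)=r_i(\psi(y))\text{ for }0\le i\le k\}
\]
has measure greater than $\frac{39}{40}$. By Lusin's continuity theorem, it has a compact subset $B$ of measure at least $\frac{39}{40}$ on which $\psi$ is continuous. Take $C\subseteq B$ as in Lemma \ref{lem:stable}(1). Then $\psi\restr C$ is an $\vec r$-chart for $a$, so $a\in D_{f(a,y)}$ for all $y\in C$.
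\end{proof}

The point to retain is that $D$ does not depend on $f$.

\section{Transitive models from weak indivisibility}\label{sec:models}

The following is our main result. Its proof occupies the whole section.

\begin{theorem}\label{thm:main}
Assume $\WI(E)$ for some countable Borel equivalence relation $E$. Then, for every real $z$ and every countable ordinal $\eta$, there is a transitive model of\/ $\ZFCm+\Vex$ containing $z$.
\end{theorem}

\begin{corollary}
The same conclusion holds if $\Einf$ or $\ET$ is indivisible.\qed
\end{corollary}

We argue by contraposition. If the conclusion fails for a pair $(z,\eta)$, it still fails when $\eta$ is increased and $z$ is replaced by a real computing it. So, for the rest of the section, let $\eta$ be infinite, let the even part of $z\subseteq\omega$ code a wellordering of type $\eta$, and assume:
\begin{equation}\tag{H}
\text{No transitive model of }\ZFCm+\Vex\text{ contains }z.
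\end{equation}
We write $L_\alpha$ for $L_\alpha[z]$. An \emph{admissible level} is an $L_\alpha$ satisfying $\KPI$. Every such level contains $z$ and $\eta$.

\SideTitle{Levels generated by sets of small rank.}

An ordinal is \emph{high} if it is a limit greater than $\eta$. For high $\lambda$, say that $L_\lambda$ is \emph{$\eta$-generated} if each of its elements is definable over it from elements of rank at most $\eta$.

\begin{lemma}\label{lem:generated}
For every high $\lambda$, the level $L_\lambda$ is $\eta$-generated.
\end{lemma}

\begin{proof}
Let $H\prec L_\lambda$ consist of the elements so definable, and suppose $H\ne L_\lambda$. By \ref{ss:L}, there is a least ordinal $\kappa<\lambda$ outside $H$, and $L_\kappa\subseteq H$. Clearly $\kappa$ is high. Let $\kappa'$ be the least ordinal of $H\cup\{\lambda\}$ above $\kappa$. It is a limit.

If $x\in H\cap L_{\kappa'}$, the least $\xi$ with $x\in L_{\xi+1}$ lies in $H\cap\kappa'=\kappa$. Thus $H\cap L_{\kappa'}=L_\kappa$. Since $L_{\kappa'}$ belongs to $H$ or equals $L_\lambda$, we get
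\[
L_\kappa\prec L_{\kappa'}.
\]
It follows that both levels satisfy $\ZFCm$. Indeed, an instance of Separation with parameters in $L_\kappa$ is witnessed in $L_{\kappa'}$ by an element of $L_{\kappa+1}$, and an instance of Collection by $L_\kappa$ itself. By elementarity these instances hold in $L_\kappa$. The other axioms are then clear.

Let $W$ be the set of elements of $L_{\kappa'}$ of rank $<\eta$. Then $W\subseteq H\cap L_{\kappa'}=L_\kappa$. So $W$ is definable over $L_\kappa$, and $W\in L_{\kappa'}$. Hence $L_{\kappa'}\models\Vex$, contrary to (H).
\end{proof}

\SideTitle{Term models.}

Let $\mathsf T$ be the theory, in the language $\{\in,\dot z\}$, consisting of:
\begin{itemize}
\item $\KPI$, $\dot z\subseteq\omega$, and $V=L[\dot z]$;
\item ``$n\in\dot z$'' for each $n\in z$, and ``$n\notin\dot z$'' for each $n\notin z$;
\item ``the even part of $\dot z$ codes an ordering isomorphic to an ordinal $\dot\eta$, and $L_\lambda$ is $\dot\eta$-generated for all limit $\lambda>\dot\eta$''.
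\end{itemize}
By Lemma \ref{lem:generated}, every admissible level satisfies $\mathsf T$.

Theories are identified with elements of $2^\omega$. Since $\mathsf T$ has definable Skolem functions, each complete consistent $U\supseteq\mathsf T$ has a pointwise definable model $\cM_U$, unique up to isomorphism. We present $\cM_U$ on $\omega$, recursively and uniformly in $U$, as in \cite[\S3]{Sam22}. Let $\cT$ be the Borel set of those $U$ for which $\cM_U$ is an $\omega$-model.

For $U\in\cT$, identify the wellfounded part of $\cM_U$ with a transitive set. Then $\dot z$ and $\dot\eta$ denote $z$ and $\eta$. The wellfounded part contains $L_{\eta+\omega}$, and every element whose rank in $\cM_U$ is at most $\eta$. The reals of $\cM_U$ are closed under $\le_h$, as in any $\omega$-model of $\KPI$. Being definable, they are all recursive in $U$. So, for reals $a,b$ (cf.\ \cite[3.3]{Sam22}),
\begin{equation}\tag{$*$}
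b\in\cM_U\ \text{ and }\ a\le_hb\implies a\le_TU.
\end{equation}

We shall need cofinally many wellfounded term models of each of continuum many colours.

\begin{lemma}\label{lem:colours}
Assume $V=L[z]$. There is a Borel map $\chi\colon\cT\to2^\omega$ with the following property. For all $b,c\in2^\omega$, there is $U\in\cT$ such that $\cM_U$ is wellfounded, $b\le_TU$ and $\chi(U)=c$.
\end{lemma}

\begin{proof}
Suppose that in $\cM_U$ the admissible levels form a set of order type $\delta+2^j(2e+1)$, where $\delta$ is zero or a limit and $j,e<\omega$. Suppose also that the $e$-th formula defines an element of $2^\omega$ over the admissible level of index $\delta+j$. Let $\chi(U)$ be that element. In all other cases let $\chi(U)$ be the zero sequence. The map $\chi$ is arithmetical.

Every real lies in a pointwise definable admissible level (cf.\ \cite[3.4]{Sam22}). Otherwise, let $a$ be the least counterexample in the canonical wellordering, and let $L_\gamma\ni a$ be admissible. All pointwise definable admissible levels lie below $\gamma$, so $a$ is definable over $L_\gamma$. By condensation, the definable elements of $L_\gamma$ collapse to a pointwise definable admissible level containing $a$, a contradiction.

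Let $(L_{\tau_\xi})_\xi$ list the admissible levels in increasing order. If $L_{\tau_\xi}$ is pointwise definable, so is $L_{\tau_{\xi+1}}$. For the definable elements of $L_{\tau_{\xi+1}}$ include its largest admissible level $L_{\tau_\xi}$, and all members of that level. They therefore collapse to an admissible level above $L_{\tau_\xi}$, which must be $L_{\tau_{\xi+1}}$.

Given $b$ and $c$, choose a pointwise definable $L_{\tau_{\delta+j}}$ containing both, with $\delta$ zero or a limit and $j<\omega$. Let the $e$-th formula define $c$ there, and set $\gamma=\tau_{\delta+2^j(2e+1)}$. As $2^j(2e+1)>j$, the level $L_\gamma$ is pointwise definable and contains $b$. Then $U=\Th(L_\gamma)$ is as required.
\end{proof}

\SideTitle{Comparing two theories.}

\begin{definition}
For distinct $U,U'\in\cT$, write $U\rhd U'$ if
\begin{enumerate}
\item $U\notin\cM_{U'}$, and
\item every nonempty set $Z\le_hU\oplus U'$ of ordinals of $\cM_U$ has a least element.
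\end{enumerate}
\end{definition}

This relation is analytic, by Kleene's theorem on quantification over hyperarithmetic reals \cite[4D.3]{Mos09}. The next proof adapts that of \cite[3.12]{Sam22}, with $\eta$-generation supplying the uniqueness of isomorphisms.

\begin{proposition}\label{prop:compare}
There are no $U_1,U_2$ such that $U_1\rhd U_2$ and $U_2\rhd U_1$. Consequently, $\rhd$ is included in an asymmetric Borel relation $\succ$ on $\cT$.
\end{proposition}

\begin{proof}
Suppose there is such a pair, and write $\cM_i=\cM_{U_i}$ and $Q=U_1\oplus U_2$. In both models, every nonempty $\Delta^1_1(Q)$ set of ordinals has a least element. For high ordinals $u$ of $\cM_1$ and $w$ of $\cM_2$, put
\[
u\simeq w\iff (L_u,\in)^{\cM_1}\cong(L_w,\in)^{\cM_2}.
\]

An isomorphism witnessing $u\simeq w$ is the identity on wellfounded elements. So it fixes $z$ and all elements of rank at most $\eta$. An $\omega$-model computes satisfaction correctly, so every element of $L_u^{\cM_1}$ really is definable over that level from such parameters. The isomorphism is therefore unique. As the only solution of a condition arithmetical in $Q$, it is $\Delta^1_1(Q)$. Thus $\simeq$, which is $\Sigma^1_1(Q)$ by definition, is also $\Pi^1_1(Q)$ by Kleene's theorem.

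Suppose $u\simeq w$ and $u\simeq w'$, with $w<w'$. Composition gives a $\Delta^1_1(Q)$ isomorphism $j\colon L_{w'}^{\cM_2}\to L_w^{\cM_2}$. Then $w>j(w)>j(j(w))>\cdots$ is a $\Delta^1_1(Q)$ descending sequence, which is impossible. So $u$ determines $w$, and likewise $w$ determines $u$.

If $\pi$ witnesses $u\simeq w$ and $u'<u$ is high, then by \ref{ss:L} a restriction of $\pi$ witnesses $u'\simeq\pi(u')$. The isomorphisms thus cohere, and their union is an isomorphism between
\[
J_1=\bigcup\{L_u^{\cM_1}\mid u\in\operatorname{dom}(\simeq)\}
\quad\text{and}\quad
J_2=\bigcup\{L_w^{\cM_2}\mid w\in\operatorname{ran}(\simeq)\}.
\]
Both sets are $\Delta^1_1(Q)$, and both include $L_{\eta+\omega}$. If $J_i\ne\cM_i$, there is a least ordinal $m_i$ of $\cM_i$ outside $J_i$. It is high, and $J_i=L_{m_i}^{\cM_i}$. Each possible case gives a contradiction.
\begin{itemize}
\item[--] Both $J_i$ are proper. Then $m_1\simeq m_2$. As we have $\omega$-models, the isomorphism extends through each of the next $\omega$ steps of the hierarchy. So $m_1+\omega\simeq m_2+\omega$, which puts $m_1$ in $J_1$.
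\item[--] Exactly one is proper, say $J_2$. Then $U_1$ is the theory of $L_{m_2}^{\cM_2}$, so $U_1\in\cM_2$. This contradicts $U_1\rhd U_2$.
\item[--] Neither is proper. Then $\cM_1\cong\cM_2$, so $U_1=U_2$.
\end{itemize}

The analytic relation $\rhd$ is thus disjoint from its converse. Let $B\supseteq{\rhd}$ be a Borel set disjoint from the converse, and put $U\succ U'$ iff $(U,U')\in B$ and $(U',U)\notin B$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Assume (H), and let $E$ be any countable Borel equivalence relation. Embedding its domain in $\cN$ and extending by equality, we may suppose that $E$ lives on $\cN$. Since $R\le_B\ET$, the failure of $\WI(E)$ will follow once we have a Borel map $h\colon\cN\to2^\omega$ such that
\begin{equation}\tag{$\dagger$}
h\text{ is $E$-invariant, and $h\circ f$ is onto for every weak reduction $f$ of $R$ to $E$.}
\end{equation}

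Enlarge $z$ so that it computes codes for $E$, for a sequence of Borel maps enumerating the $E$-classes, and for the map $a\mapsto d_a$. The inner model $L[z]$ satisfies $\ZFCm$ and (H), and the coded objects have the same properties there. Moreover, $(\dagger)$ is a $\Pi^1_2$ property of $z$ and a code for $h$. Indeed, by \ref{ss:sections} its second clause says: for all reals $c$ and all Borel codes for maps $f$ and $n$, if $f$ is a homomorphism and $(n,f)$ is injective, then $h(f(p))=c$ for some $p$. Here the hypotheses are $\Pi^1_1$ and the conclusion is $\Sigma^1_1$. By Shoenfield's theorem we may therefore assume $V=L[z]$.

Take $D$, $\chi$ and $\succ$ from \ref{thm:recover}, \ref{lem:colours} and \ref{prop:compare}. Choose Borel maps $e_n$ with $D_x=\{e_n(x)\mid n<\omega\}$. Say that $U$ \emph{wins at} $x$ if $U\in D_x\cap\cT$, and $U\succ U'$ for every other $U'\in D_x\cap\cT$. By asymmetry, at most one theory wins at $x$. Define
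\[
h(x)=\begin{cases}\chi(U)&\text{if $U$ wins at $x$,}\\
\text{the zero sequence}&\text{if no theory wins at $x$.}\end{cases}
\]
This map is Borel and $E$-invariant. Let $f$ be a weak reduction of $R$ to $E$, and let $c\in2^\omega$. We must show that $h\circ f$ takes the value $c$.

Fix a Borel map $q\colon2^\omega\to\cN$ such that $q(a)$ eventually strictly dominates every total function recursive in $a$. For $a\in2^\omega$ and $m<\omega$, let $\ell_a(m)$ be the least $l$ such that
\[
\mu\{y\mid(\exists n\le m)\ q(e_n(f(a,y)))(m)>l\}<2^{-m}.
\]
The map $a\mapsto\ell_a$ is Borel \cite[17.25]{Kec95}. Hence there is a real $b$ such that $\ell_a\le_ha\oplus b$ for all $a$. By Lemma \ref{lem:colours}, choose $U\in\cT$ with $\cM_U$ wellfounded, $b\le_TU$ and $\chi(U)=c$. Then $\ell_U\le_hU$.

By the Borel--Cantelli lemma, for almost every $y$ the function $\ell_U$ eventually dominates $q(a')$ for each $a'\in D_{f(U,y)}$. In view of Theorem \ref{thm:recover}(2), we can therefore choose $y$ such that, for $x=f(U,y)$,
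\[
U\in D_x,\quad\text{and}\quad \ell_U\not\le_Ta'\ \text{ for all }a'\in D_x.
\]
Let $U'\in D_x\cap\cT$ be different from $U$. If $U$ belonged to $\cM_{U'}$, then $(*)$ would give $\ell_U\le_TU'$. So $U\notin\cM_{U'}$. Since $\cM_U$ is wellfounded, it follows that $U\rhd U'$, whence $U\succ U'$. Thus $U$ wins at $x$, and $h(f(U,y))=\chi(U)=c$.
\end{proof}

\section{Borel determinacy and the partition theorems}\label{sec:det}

We now combine Theorem \ref{thm:main} with the known implications. The new step below is $(6)\Rightarrow(7)$. A relation is \emph{weakly universal} if $\Einf$ weakly reduces to it.

\begin{theorem}\label{thm:equiv}
Over $\ZFCm$, the following are equivalent.
\begin{enumerate}
\item All Borel games on $\omega$ are determined.
\item For every $\Einf$-invariant Borel map $h$ into $2^\omega$, the restriction of $\Einf$ to some fibre of $h$ is universal.
\item $\Einf$ is indivisible.
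\item $\ET$ is indivisible.
\item For every Turing invariant Borel set, Turing equivalence is weakly universal on that set or on its complement.
\item $\WI(E)$ holds for some countable Borel equivalence relation $E$.
\item For every real $z$ and countable ordinal $\eta$, there is a transitive model of\/ $\ZFCm+\Vex$ containing $z$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$. We recall the argument of \cite{MSS16}. By the theorem of Slaman and Steel, proved there by forcing in arithmetic, arithmetic equivalence $\equiv_A$ is universal. By relativization, so is its restriction to any arithmetic cone. Let $g$ reduce $\equiv_A$ to $\Einf$. By Martin's cone lemma \cite{Mar68}, applied to each bit, $h\circ g$ is constant on a Turing cone, hence on an arithmetic cone. So $g$ reduces a universal relation into one fibre of $h$.

$(2)\Rightarrow(3)$. Apply (2) to the characteristic function of the saturation $[B]$ of a Borel set $B$. By Lusin--Novikov, $\Einf\restr[B]\le_B\Einf\restr B$.

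$(1)\Rightarrow(4)$. Marks \cite[Theorems 1.2 and 1.3]{Mks17} derives the following from Borel determinacy, without Power Set: if the domain of $F(\Gamma_0*\Gamma_1)$ is partitioned into Borel sets $A_0,A_1$, then $F(\Gamma_j)\le_BF(\Gamma_0*\Gamma_1)\restr A_j$ for some $j$. Take $\Gamma_0=\Gamma_1=\F_2$, and pull the given partition back along a reduction of $F(\F_4)$ to $\ET$.

$(1)\Rightarrow(5)$. One of the two sets includes a cone, with base $b$ say. Realize $\Einf$ as the orbit relation of the shift on $2^{\F_2}$. The shifts are recursive, so $x\mapsto x\oplus b$ is a weak reduction into that cone.

Each of (3), (4), (5) implies (6), by considering the set $\{x\mid h(x)(0)=0\}$.

$(6)\Rightarrow(7)$ is Theorem \ref{thm:main}.

$(7)\Rightarrow(1)$. Martin's proof \cite{Mar75} shows in $\ZFCm$ that, for countable $\alpha$, the existence of $V_{\omega+\alpha+\omega}$ implies $\boldsymbol\Sigma^0_\alpha$ determinacy. (This bound is generous; for exact ones see \cite{Hac15}.) Let $z$ code both $\alpha$ and a given $\boldsymbol\Sigma^0_\alpha$ set. Take a model as in (7), with $\eta=\omega+\alpha+\omega$. It contains a strategy which it regards as winning for one of the players. That assertion is $\Pi^1_1$, so it is true by Mostowski's theorem.
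\end{proof}

\begin{remark}
Expressed through codes, (1)--(5) are $\Pi^1_3$ sentences. Since $\ZFCm$ is $\Pi^1_4$-conservative over second-order arithmetic \cite[\S1]{MS12}, their equivalence is provable in second-order arithmetic as well.
\end{remark}

\begin{corollary}[$\mathsf{ZFC}$]\label{cor:ZC}
Consider the statement:
\begin{quote}
Every countable Borel equivalence relation splits into two invariant Borel pieces, to neither of which $\ET$ weakly reduces.
\end{quote}
For each countable $\eta$, it holds in some transitive model of\/ $\ZFCm+\Vex$. It also holds in some transitive model of Zermelo set theory with Choice.
\end{corollary}

\begin{proof}
We may assume $\eta\ge\omega+\omega$. Let $z$ code $\eta$. Among the transitive models of $\ZFCm+\Vex$ containing $z$, choose $M$ of least rank. Then $M$ satisfies (H). By Theorem \ref{thm:main}, in $M$ every countable Borel equivalence relation $E$ carries a map $h$ refuting $\WI(E)$. Split the space according to the value of $h(x)(0)$.

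Finally, $V_{\omega+\omega}^M$ satisfies Zermelo set theory with Choice. It has the same reals and sets of reals as $M$, so the statement holds there too.
\end{proof}

\section{Appendix}

We prove Proposition \ref{prop:group}.

\begin{proof}[Proof of \textup{(1)}]
Since $2$ is a unit of $\Z_3$, the closure of $\Lambda$ in $K$ contains all elementary matrices. So $\Lambda$ maps onto each $K/K_n=\SL_2(\Z/3^n\Z)$. By Sanov's description, $\Lambda$ is a congruence subgroup of $\SL_2(\Z)$, of level $4$. Selberg's theorem then implies that the Cayley graphs of the groups $K/K_n$, for the two generators of $\Lambda$ and their inverses, form a family of expanders \cite[\S\S4.3--4.4]{Lub94}.

Let $P_0$ average the left translations by these four elements and by four copies of the identity. By expansion, there is $\rho<1$ such that $P_0$ has norm at most $\rho$ on the functions of mean zero on $K/K_n$, for all $n$. These functions are dense in the mean zero subspace of $L^2(K,\mu)$. Take $P=P_0^N$, where $\rho^N\le\frac1{40}$. It is the average over a list of $8^N$ elements of $\Lambda$.
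\end{proof}

\begin{proof}[Proof of \textup{(2)}]
For $1\ne w\in\Lambda*\langle t\rangle$, let $Z_w=\{d\in K\mid w(d)=1\}$. It suffices to show that each of these closed sets is nowhere dense. The complement of their union is then a dense $G_\delta$ in the perfect space $K$, and so includes a Cantor set.

If $w\in\Lambda$, then $Z_w$ is empty. Otherwise write $w=g_0t^{n_1}g_1\cdots t^{n_r}g_r$, with all $n_i\ne0$ and $g_1,\dots,g_{r-1}\ne1$. Choose $1\ne u\in\Lambda$ commuting with none of $g_1,\dots,g_{r-1}$. Baumslag's lemma on free groups \cite{Bau62} says that $g_0u^{m_1}g_1\cdots u^{m_r}g_r\ne1$ whenever all the $|m_i|$ are large enough. So $w(u^N)\ne1$ for large $N$.

The equation $w(d)=1$ thus defines a proper Zariski closed subset of $\SL_2$. On the other hand, each $K_n$ with $n\ge1$ is Zariski dense. Indeed, three entries of its matrices range freely over infinite sets, and these entries parametrize a Zariski open subset of the irreducible variety $\SL_2$. Hence $Z_w$ includes no coset of any $K_n$.
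\end{proof}

\end{document}
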